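\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}
\newcommand{\va}{\mathbf{a}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vA}{\mathbf{A}}
\newcommand{\vD}{\mathbf{D}}
\newcommand{\vF}{\mathbf{F}}
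\newcommand{\vG}{\mathbf{G}}
\newcommand{\vH}{\mathbf{H}}
\newcommand{\vI}{\mathbf{I}}
\newcommand{\vM}{\mathbf{M}}
\newcommand{\vP}{\mathbf{P}}
\newcommand{\vQ}{\mathbf{Q}}
\newcommand{\vW}{\mathbf{W}}
\newcommand{\vzero}{\mathbf{0}}
\newcommand{\vPhi}{\boldsymbol{\Phi}}
\newcommand{\vPi}{\boldsymbol{\Pi}}
\newcommand{\vSigma}{\boldsymbol{\Sigma}}
\newcommand{\vphi}{\boldsymbol{\varphi}}

\begin{document}

\title{Euclidean Kernels of Sparse Matrices and Their Application to Compressed Sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The kernel of a dense random $\frac n2\times n$ matrix is almost Euclidean: on it, the $\ell_1$ and $\ell_2$ norms are proportional up to a bounded distortion. Guruswami, Lee and Wigderson asked whether a sparse matrix can have such a kernel. The known constructions use $n^\delta$ nonzero entries per row to reach distortion $\exp(O(1/\delta))$. Random sparse matrices do no better, and it has been suggested that this tradeoff is inherent.

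We show that it is not. Bounded distortion is attained by integer matrices whose rows have $\ell_1$ norm $\exp(O(\sqrt{\log n}))=n^{o(1)}$. More generally, $m$ rows of $\ell_1$ norm $\exp(O(\sqrt{\log n\,\log(en/m)}))$ attain the optimal Garnaev--Gluskin bound, and hence give $\ell_2/\ell_1$ sparse recovery from the optimal number of measurements. In the other direction, bounded distortion in proportional dimension forces an integer matrix to have a row of $\ell_1$ norm $(\log n)^{\Omega(1)}$. This rules out every sign matrix with $O(1)$ nonzero entries per row. The case of polylogarithmic sparsity, and that of constant sparsity with arbitrary real entries, remain open.
\end{abstract}

\section{Introduction}\label{sec:intro}

A basic task in compressed sensing is to recover a nearly sparse signal $\vx_0\in\R^n$ from $m<n$ linear measurements $\vy=\vA\vx_0$. The standard decoder is basis pursuit,
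\begin{equation}\label{equ:bp}
\widehat\vx\in\arg\min\|\vx\|_1\quad\text{subject to}\quad\vA\vx=\vy.
\end{equation}
Its accuracy is governed by the geometry of $\ker\vA$. The \emph{distortion} of a nonzero subspace $X\subset\R^n$ is
\[
\Delta(X):=\max_{\vx\in X\setminus\{\vzero\}}\frac{\sqrt n\,\|\vx\|_2}{\|\vx\|_1}\in[1,\sqrt n].
\]
When $\Delta(\ker\vA)$ is bounded, the kernel is called almost Euclidean, and \eqref{equ:bp} is accurate in the $\ell_2$ norm at sparsity proportional to $n$ \cite{KT07}.

We would also like each measurement to involve few coordinates, as the parity checks of a low density code do. Suppose that $\dim\ker\vA\geq\rho n$ for a fixed $\rho\in(0,1)$. Two questions arise.
\begin{itemize}
\item[(Q1)] Can $\ker\vA$ have bounded distortion if each row has $O(1)$, or polylogarithmically many, nonzero entries?
\item[(Q2)] Can it have bounded distortion with any subpolynomial number $n^{o(1)}$ of nonzero entries per row?
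\end{itemize}
The first question goes back to Guruswami, Lee and Wigderson \cite{GLW08}, and is Question 1 of Guruswami, Manohar and Mosheiff \cite{GMM22}. The second concerns a barrier shared by all the constructions examined in \cite{GMM22}. The next two subsections review what is known.

\subsection{The Dense Case}

Almost Euclidean subspaces of proportional dimension were found by Figiel, Lindenstrauss and Milman \cite{FLM77} and by Kashin \cite{K77}. Garnaev and Gluskin \cite{GG84} determined the dependence on the codimension. There are $m\times n$ matrices with
\begin{equation}\label{equ:gg}
\|\vx\|_2\leq C\sqrt{\frac{\log(en/m)}{m}}\,\|\vx\|_1\qquad\text{for all }\vx\in\ker\vA,
\end{equation}
and whenever the coefficient on the right is less than one, it is optimal up to the value of $C$. See \cite[Chapter 10]{FRbook}.

One route to \eqref{equ:gg} is the restricted isometry property. This asks for more than is needed, since it is enough that $\|\vA\vx\|_2$ stay positive on unit vectors of small $\ell_1$ norm. Mendelson's small ball method \cite{KM15,T15} gives such one-sided bounds without concentration, and was applied to sparse recovery in \cite{LM17,DLR18}.

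Our starting point is the work of Casazza, Chen and Lynch \cite{CCL} on products $\vPhi\vD$, where $\vD$ is a fixed dictionary and $\vPhi$ is subgaussian. They showed that the null space property passes from $\vD$ to $\vPhi\vD$ with the optimal order of rows. Their argument asks little of the dictionary. The small ball probability needs only a lower bound for $\vD$, and the width, estimated by soft thresholding, needs only its column norms. They also point out that the null space property depends on the kernel alone. We will use both observations.

\subsection{The Sparse Case}

If $\ell_2$ is replaced by $\ell_p$ with $p<2$, then a bounded number of nonzero entries per row suffices \cite{BGIKS08,Kar11,GMM22}. The Euclidean case behaves differently. For instance, sparse matrices cannot have the $\ell_2$ restricted isometry property in the proportional regime \cite{GMM23}.

The known positive results come from coding theory. Guruswami, Lee and Razborov \cite{GLR10} imposed local constraints along expander graphs. Building on this, \cite{GLW08} obtained kernels of proportional dimension with $L$ nonzero entries per row and
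\begin{equation}\label{equ:old}
\Delta(\ker\vA)\leq n^{O(1/\log L)}.
\end{equation}
Indyk and Szarek \cite{IS10} reached similar parameters with tensor products. The bound \eqref{equ:old} is constant only when $L=n^{\Omega(1)}$.

It was then proved in \cite{GMM22} that a random signed biregular matrix, with $L\leq n^c$ nonzero entries per row, has distortion at least $n^{\Omega(1/\log L)}$ with high probability. The authors interpret this as evidence that \eqref{equ:old} is tight for sparse constructions in general, which would make the answer to (Q2) negative. Their lower bound concerns random matrices, so it leaves (Q1) open even for entries in $\{0,\pm1\}$.

\subsection{Our Contribution and Organization}

Our main result, Theorem \ref{thm:main}, answers (Q2) affirmatively. It gives integer matrices that satisfy \eqref{equ:gg} and whose rows have $\ell_1$ norm at most $\exp(C\sqrt{\log n\,\log(en/m)})$. Theorem \ref{thm:tradeoff} deduces that the exponent $1/\log L$ in \eqref{equ:old} can be replaced by $1/\log^2L$, at the cost of a power of $\log L$.

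The proof has two steps. We first extend the preservation theorem of \cite{CCL} to a sparse random $\vPhi$, and apply it to a dictionary made of two Walsh--Hadamard matrices. The product $\vPhi\vD$ has the right kernel, but it is dense. We then describe a large subspace of this kernel by sparse equations. This step is inspired by the theorem of Alman and Williams \cite{AW17} that the Walsh--Hadamard matrix is the sum of a sparse matrix and a matrix of low rank.

We answer (Q1) only in part. Theorem \ref{thm:lower} excludes constant sparsity for all sign matrices, and more generally for integer matrices with entries of size $(\log n)^{o(1)}$. We do not decide the polylogarithmic case, nor the constant case with unrestricted real entries.

Section \ref{sec:prelims} collects notation and two quoted estimates. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}. Section \ref{sec:small} treats sparser rows, and Section \ref{sec:concl} discusses what remains of (Q1).

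\section{Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$ and $\ve_j$ for the standard basis vectors. The restriction of $\vx$ to $T$ is $\vx_T$, and $\vM_{T,U}$ is the submatrix of $\vM$ with rows in $T$ and columns in $U$. The operator and Frobenius norms are $\|\vM\|_2$ and $\|\vM\|_F$. Logarithms are natural unless a base is shown. Unless stated otherwise, $C$ and $c$ denote positive absolute constants that may change from line to line.

\subsection{Sparse Rows and Flat Vectors}

\begin{definition}
The \emph{weight} of a matrix $\vA$ is $\wt(\vA):=\max_i\sum_j|A_{ij}|$.
\end{definition}

The weight is subadditive and submultiplicative. For an integer matrix, it bounds both the number of nonzero entries in a row and their size.

\begin{definition}
A \emph{$K$-term random vector} in $\R^d$ is
\[
\vphi=\sqrt{\frac dK}\,\sum_{l=1}^K\e_l\ve_{j_l},
\]
where the indices $j_l\in[d]$ and the signs $\e_l\in\{\pm1\}$ are uniform and all independent.
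\end{definition}

Such a vector usually misses a given coordinate. It can therefore detect only vectors whose mass is partly spread out, in the following sense.

\begin{definition}
A vector $\vz\in\R^d$ is \emph{$(K,\eta)$-flat} if there is a set $J\subset[d]$ with $\|\vz_J\|_\infty\leq\sqrt{K/d}$ and $\|\vz_J\|_2\geq\eta$.
\end{definition}

\subsection{The Walsh--Hadamard Matrix}

For $n=4^k$ with $k\geq1$, put
\[
\vh:=\frac12\begin{pmatrix}1&1\\1&-1\end{pmatrix}^{\otimes2},\qquad\vH:=\vh^{\otimes k}\in\R^{n\times n}.
\]
Both matrices are symmetric and orthogonal, and $\vH$ has entries $\pm n^{-1/2}$. Since $\vh$ has trace zero, each of its eigenvalues $\pm1$ has multiplicity two. We will use this special case of the main chaining lemma of Rudelson and Vershynin.

\begin{lemma}[{\cite[Section 3]{RV08}}]\label{lem:RV}
Let $n\geq2$, let $\vu_1,\dots,\vu_n\in\{\pm1\}^n$, and let $\e_1,\dots,\e_n$ be independent uniform signs. For $1\leq r\leq n$,
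\[
\E\max_{|T|\leq r}\Big\|\Big(\sum_i\e_i\vu_i\vu_i^\top\Big)_{T,T}\Big\|_2
\leq C\sqrt r\,\log^2n\;\max_{|T|\leq r}\Big\|\Big(\sum_i\vu_i\vu_i^\top\Big)_{T,T}\Big\|_2^{1/2}.
\]
\end{lemma}

\subsection{The Small Ball Method}

\begin{theorem}[{\cite[Proposition 5.1]{T15}}, after \cite{KM15}]\label{thm:smallball}
Let $S\subset\R^n$, and let the rows $\vf_1,\dots,\vf_m$ of $\vF$ be independent copies of a random vector $\vf\in\R^n$. With uniform signs $\e_i$ independent of each other and of $\vF$, define
\[
Q_\xi:=\inf_{\vx\in S}\Pr\big(|\langle\vf,\vx\rangle|\geq\xi\big),\qquad
W_m:=\E\sup_{\vx\in S}\Big\langle\vx,\frac1{\sqrt m}\sum_{i=1}^m\e_i\vf_i\Big\rangle.
\]
For all $\xi,t>0$, with probability at least $1-e^{-t^2/2}$,
\[
\inf_{\vx\in S}\|\vF\vx\|_2\geq\xi\sqrt m\,Q_{2\xi}-2W_m-\xi t.
\]
\end{theorem}

\section{Main Results}\label{sec:main}

\subsection{Preservability Under Sparse Maps}

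The first theorem is a counterpart of the preservation theorem of \cite{CCL} for sparse rows.

\begin{theorem}\label{thm:preserve}
Let $\vD\in\R^{d\times n}$ have columns of Euclidean norm at most one. Let $1\leq s\leq n$ and $0<\eta\leq1$, and let
\[
S\subset\{\vx\in\R^n:\|\vx\|_2\leq1,\ \|\vx\|_1\leq\sqrt s\}
\]
be such that $\vD\vx$ is $(K,\eta)$-flat for every $\vx\in S$. Let $\vPhi\in\R^{m\times d}$ have independent $K$-term random rows, and assume $mK\geq d\log(en/s)$. Then, with probability at least $1-\exp(-2^{-17}\eta^4m)$,
\[
\inf_{\vx\in S}\|\vPhi\vD\vx\|_2\geq\frac{\eta^3}{768}\sqrt m-6\sqrt{s\log(en/s)}.
\]
\end{theorem}

Our dictionary will be built from $\vH$. The next theorem lets us replace $\vH$ by a sparse matrix after imposing a small number of sparse equations.

\begin{theorem}\label{thm:model}
Let $n=4^k$ and let $b\geq1$ be an integer. There are $n\times n$ integer matrices $\vP$ and $\vQ$ of weight at most $2^{120\sqrt{kb}}$, and an integer $g\geq0$, such that
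\[
\rank\vQ\leq2^{-b}n\qquad\text{and}\qquad\vP\vx=2^g\vH\vx\quad\text{for all }\vx\in\ker\vQ.
\]
\end{theorem}

\begin{remark}
A decomposition of $\vH$ into a sparse part and a low rank part, as in \cite{AW17}, gives agreement with a sparse matrix on some large subspace. Here that subspace is itself the kernel of a sparse matrix. We need this because a single uncontrolled vector can ruin the distortion.
\end{remark}

\subsection{Euclidean Kernels and Sparse Recovery}

Together, the two theorems lead to our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For all $n\geq2$ and $1\leq m\leq n$, there is an $m\times n$ integer matrix $\vA$ with
\[
\wt(\vA)\leq\exp\Big(C\sqrt{\log n\,\log(en/m)}\Big)
\]
and
\[
\|\vx\|_2\leq C\sqrt{\frac{\log(en/m)}{m}}\,\|\vx\|_1\qquad\text{for all }\vx\in\ker\vA.
\]
In particular, for each fixed $\rho\in(0,1)$ there are matrices with $\exp(O(\sqrt{\log n}))$ nonzero entries per row whose kernels have dimension at least $\rho n$ and distortion $O(1)$.
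\end{theorem}

Write $\sigma_s(\vx)$ for the $\ell_1$ distance from $\vx$ to the set of $s$-sparse vectors.

\begin{corollary}\label{cor:recovery}
Let $s\in[n]$ and $C's\log(en/s)\leq m\leq n$, where $C'$ is a sufficiently large absolute constant. For the matrix of Theorem \ref{thm:main} and every $\vx_0\in\R^n$, each solution of \eqref{equ:bp} satisfies
\[
\|\widehat\vx-\vx_0\|_2\leq\frac{\sigma_s(\vx_0)}{\sqrt s}.
\]
\end{corollary}

The number of measurements has the optimal order, and each of them involves $n^{o(1)}$ coordinates whenever $m=n^{1-o(1)}$. On the other hand, the weight cannot be bounded.

\begin{theorem}\label{thm:lower}
Let $n\geq3$, $L\geq1$ and $0<\rho<1$. If $\vA$ is an integer matrix with $n$ columns, $\wt(\vA)\leq L$ and $\dim\ker\vA\geq\rho n$, then
\[
\Delta(\ker\vA)\geq c\sqrt{\frac{\rho\log\log n}{\log(2L/\rho)}}.
\]
\end{theorem}

\begin{remark}
Fix $\rho$ and a sufficiently large constant bound on the distortion. By Theorems \ref{thm:main} and \ref{thm:lower}, the least possible weight of an integer matrix lies between $(\log n)^{\Omega(1)}$ and $\exp(O(\sqrt{\log n}))$.
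\end{remark}

\section{Proofs of the Results}\label{sec:proofs}

Section \ref{sec:pres} proves Theorem \ref{thm:preserve}, and Section \ref{sec:dict} supplies a dictionary to which it applies. Section \ref{sec:model} proves Theorem \ref{thm:model}. These are combined in Section \ref{sec:assemble}. The lower bound, in Section \ref{sec:lower}, is independent of the rest.

\subsection{Preservability Under a Sparse Map}\label{sec:pres}

Following the plan of \cite{CCL}, we estimate the two quantities in Theorem \ref{thm:smallball} for $\vf=\vD^\top\vphi$.

\begin{lemma}\label{lem:Q}
If $\vphi$ is a $K$-term random vector and $\vz$ is $(K,\eta)$-flat with $0<\eta\leq1$, then
\[
\Pr\big(|\langle\vphi,\vz\rangle|\geq\eta/2\big)\geq\eta^2/96.
\]
\end{lemma}

\begin{proof}
Let $J$ be as in the definition of flatness, and put
\[
V=\frac dK\sum_{l=1}^Kz_{j_l}^2,\qquad V'=\frac dK\sum_{l=1}^Kz_{j_l}^2\mathbf 1_{\{j_l\in J\}}\leq V.
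\]
The variable $V'$ is a sum of independent variables with values in $[0,1]$, and its mean is $\mu=\|\vz_J\|_2^2\geq\eta^2$. Thus $\E(V')^2\leq\mu^2+\mu$, and the Paley--Zygmund inequality gives
\[
\Pr(V\geq\eta^2/2)\geq\Pr(V'\geq\mu/2)\geq\frac{\mu}{4(\mu+1)}\geq\frac{\eta^2}{8}.
\]
Given the indices, $\langle\vphi,\vz\rangle$ is a sum with independent signs, with second moment $V$ and fourth moment at most $3V^2$. By Paley--Zygmund again, its square is at least $V/2$ with conditional probability at least $1/12$. Multiplying the two probabilities proves the lemma.
\end{proof}

\begin{lemma}\label{lem:W}
Under the assumptions of Theorem \ref{thm:preserve}, we have $W_m\leq3\sqrt{s\log(en/s)}$.
\end{lemma}

\begin{proof}
Let $\va=m^{-1/2}\sum_i\e_i\vD^\top\vphi_i$, and put $M=mK$ and $\lambda=\sqrt{\log(en/s)}\geq1$. Each coordinate $a_j$ is a sum of $M$ independent copies of $Z=\sqrt{d/M}\,\e D_{lj}$, where $l\in[d]$ and the sign $\e$ are uniform and independent. The bound on the columns gives
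\[
\E Z^2\leq1/M,\qquad\lambda|Z|\leq\lambda\sqrt{d/M}\leq1.
\]
Since $Z$ is symmetric and $\cosh u\leq1+u^2$ for $|u|\leq1$, we get $\E e^{\pm\lambda a_j}\leq(1+\lambda^2/M)^M\leq e^{\lambda^2}$.

Let $\vv$ be the soft thresholding of $\va$ at level $2\lambda$, that is, $v_j=\operatorname{sign}(a_j)(|a_j|-2\lambda)_+$. From $(u_+)^2\leq e^u$ we obtain
\[
\E v_j^2\leq\lambda^{-2}\,\E e^{\lambda(|a_j|-2\lambda)}\leq2e^{-\lambda^2}\leq s/n.
\]
Hence $\E\|\vv\|_2\leq\sqrt s$, whatever the dependence between the coordinates. For $\vx\in S$,
\[
\langle\vx,\va\rangle\leq\|\vx\|_1\|\va-\vv\|_\infty+\|\vx\|_2\|\vv\|_2\leq2\lambda\sqrt s+\|\vv\|_2.
\]
It follows that $W_m\leq(2\lambda+1)\sqrt s\leq3\lambda\sqrt s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:preserve}]
Apply Theorem \ref{thm:smallball} to $\vF=\vPhi\vD$ with $\xi=\eta/4$ and $t=\eta^2\sqrt m/192$. Lemma \ref{lem:Q} gives $Q_{2\xi}\geq\eta^2/96$, so $\xi\sqrt m\,Q_{2\xi}-\xi t\geq\eta^3\sqrt m/768$. Lemma \ref{lem:W} bounds $W_m$, and $t^2/2\geq2^{-17}\eta^4m$.
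\end{proof}

\subsection{A Dictionary with Flat Range}\label{sec:dict}

Ailon and Chazelle \cite{AC09} used a randomized Hadamard transform to prepare a fixed vector for sparse measurements. With two transforms, Lemma \ref{lem:RV} makes part of every vector flat.

\begin{lemma}\label{lem:dict}
Let $n=4^k$. There is a diagonal sign matrix $\vSigma$ such that the isometry
\[
\vD=\frac1{\sqrt2}\begin{pmatrix}\vH\\\vH\vSigma\end{pmatrix}\in\R^{2n\times n}
\]
maps every unit vector to a $(K,1/2)$-flat vector, for all $K\geq C\log^4n$.
\end{lemma}

\begin{proof}
Let $\vSigma$ have independent uniform signs on its diagonal, and put $\vW=\vH\vSigma\vH$. Lemma \ref{lem:RV}, applied to the columns of $\sqrt n\,\vH$, gives
\[
\E\max_{|T|\leq r}\|\vW_{T,T}\|_2\leq C\sqrt{r/n}\,\log^2n.
\]
Take $r=\lfloor cn/\log^4n\rfloor$ with $c$ small, and fix $\vSigma$ for which the maximum is at most $1/2$. If $r=0$, any $\vSigma$ will do. We have
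\[
\vD\vD^\top=\frac12\begin{pmatrix}\vI&\vW\\\vW&\vI\end{pmatrix}.
\]
If $U\subset[2n]$ and $|U|\leq r$, the off-diagonal block of $(2\vD\vD^\top)_{U,U}$ is a submatrix of some $\vW_{T,T}$ with $|T|\leq r$. Therefore $\|(\vD\vD^\top)_{U,U}\|_2\leq3/4$.

Let $\vx$ be a unit vector, let $U$ index the $r$ largest entries of $\vz=\vD\vx$ in absolute value, and let $J=U^c$. Then $\|\vz_U\|_2^2\leq3/4$, so $\|\vz_J\|_2\geq1/2$. Moreover $\|\vz_J\|_\infty^2\leq1/(r+1)\leq K/(2n)$ for $K\geq(2/c)\log^4n$.
\end{proof}

\subsection{A Sparse Substitute for the Hadamard Matrix}\label{sec:model}

The matrix $\vH$ is the product of $k$ commuting sparse involutions, so we begin with the product of $k$ signs. For $T\subset[k]$ and $\omega\in\{\pm1\}^k$, let $\chi_T(\omega)=\prod_{i\in T}\omega_i$. For a polynomial $p=\sum_Tc_T\chi_T$, put $\|p\|=\sum_T|c_T|$. This norm is submultiplicative.

It is classical that $\chi_{[k]}$ agrees on most of the cube with a polynomial of degree $O(\sqrt k)$, by interpolation on the middle layers; see \cite{ABFR94}. Counting all monomials of that degree would cost a factor $\log k$ in our exponent. We avoid this loss by repeatedly halving the degree with binary codes. The codes come from the usual Gilbert--Varshamov argument.

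\begin{lemma}\label{lem:halve}
Let $a\geq1$ be an integer and let $T\subset[k]$ have size $\ell\geq4a$. There are subsets $T_1,\dots,T_{2^a-1}$ of $T$ and a set $B\subset\{\pm1\}^k$ of density $2^{-a}$ such that
\[
\sqrt{2|T_i|}\leq\sqrt\ell+\sqrt a\quad\text{for all }i,\qquad-\sum_i\chi_{T_i}=(1-2^a\mathbf 1_B)\,\chi_T.
\]
\end{lemma}

\begin{proof}
Choose a uniformly random linear map $\F_2^a\to\F_2^T$. By Hoeffding's inequality, the image of a given nonzero vector has at most $\ell/2-\sqrt{a\ell}$ ones with probability at most $e^{-2a}$. Since $2^ae^{-2a}<1$, there is a map for which this happens to no nonzero vector. It is injective because $\ell/2-\sqrt{a\ell}\geq0$.

View its image as a group $\mathcal C$ of $2^a$ subsets of $T$ under symmetric difference. Let the $T_i$ be the sets $T\setminus U$ with $\emptyset\neq U\in\mathcal C$. Then $2|T_i|\leq\ell+2\sqrt{a\ell}\leq(\sqrt\ell+\sqrt a)^2$.

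Let $B$ be the set on which $\chi_U=1$ for all $U\in\mathcal C$. It has density $2^{-a}$, and $\sum_{U\in\mathcal C}\chi_U=2^a\mathbf 1_B$. Multiplying by $\chi_T$ gives $\chi_T+\sum_i\chi_{T_i}=2^a\mathbf 1_B\chi_T$.
\end{proof}

Where the sum $-\sum_i\chi_{T_i}$ differs from $\chi_T$, its absolute value is $2^a-1$. For $a\geq2$, an error can thus be recognized without knowing $\chi_T$. This is the source of the second polynomial below.

\begin{lemma}\label{lem:poly}
Let $k,b\geq1$ be integers and $R=\sqrt{kb}$. There are polynomials $p,q$ on $\{\pm1\}^k$ with integer coefficients, degree at most $48R$ and $\|p\|,\|q\|\leq2^{24R}$, such that
\begin{enumerate}[(i)]
\item the set where $q\neq0$ has density at most $2^{-b}$;
\item $p(\omega)=\chi_{[k]}(\omega)$ whenever $q(\omega)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $b>k$, take $p=\chi_{[k]}$ and $q=0$. Otherwise let $J\geq0$ be the integer with $2^J\leq\sqrt{k/b}<2^{J+1}$, and set $a_j=2^{j+1}b-1\geq3$ for $1\leq j\leq J$. Then
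\begin{equation}\label{equ:aj}
a_j-\sum_{i<j}a_i=4b+j-2\geq b+j,\qquad a_j\leq2R,\qquad\sum_{j=1}^Ja_j\leq4R.
\end{equation}

We build a rooted tree whose nodes $v$ carry sets $T_v\subset[k]$. The root has depth zero and carries $[k]$. Suppose $v$ has depth $j-1<J$ and $|T_v|\geq4a_j$. Apply Lemma \ref{lem:halve} to $T_v$ with $a=a_j$, give $v$ one child for each of the $2^{a_j}-1$ resulting subsets, and call the exceptional set $B_v$. All other nodes are leaves.

We first bound the size of the tree and of its leaves. By \eqref{equ:aj} there are at most $\Lambda:=2^{4R}$ leaves, and there are fewer internal nodes than leaves. A leaf of depth less than $J$ has $|T_v|\leq8R$. If $\ell_0=k,\ell_1,\dots,\ell_J$ are the set sizes along a path to depth $J$, then Lemma \ref{lem:halve} gives
\[
\sqrt{2^j\ell_j}\leq\sqrt{2^{j-1}\ell_{j-1}}+\sqrt{2^{j-1}a_j}\leq\sqrt{2^{j-1}\ell_{j-1}}+2^j\sqrt b.
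\]
Summing over $j$ yields $\sqrt{2^J\ell_J}\leq\sqrt k+2^{J+1}\sqrt b$, and so
\[
\ell_J\leq2^{1-J}k+2^{J+3}b\leq12R.
\]
Thus every leaf has $|T_v|\leq12R$.

Define $p_v=\chi_{T_v}$ at a leaf. At an internal node, let $p_v=-\sum_up_u$, with the sum over the children of $v$. Put
\[
p=p_{\mathrm{root}},\qquad q=\sum_{v\text{ internal}}(p_v^2-1)^2.
\]
Each $p_v$ has degree at most $12R$ and $\|p_v\|\leq\Lambda$. Hence $q$ has degree at most $48R$ and $\|q\|\leq\Lambda(\Lambda^2+1)^2\leq\Lambda^6$, where we used $\Lambda\geq16$.

Call $v$ \emph{correct at} $\omega$ if $p_v(\omega)=\chi_{T_v}(\omega)$. Leaves are always correct. If $v$ is internal of depth $j-1$ and all its children are correct at $\omega$, then
\begin{equation}\label{equ:correct}
p_v(\omega)=\big(1-2^{a_j}\mathbf 1_{B_v}(\omega)\big)\chi_{T_v}(\omega).
\end{equation}
If $\omega$ lies in no $B_v$, induction from the leaves shows that every node is correct, so $q(\omega)=0$. By \eqref{equ:aj}, the union of the sets $B_v$ has density at most
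\[
\sum_{j=1}^J2^{a_1+\dots+a_{j-1}}2^{-a_j}\leq\sum_{j\geq1}2^{-b-j}=2^{-b}.
\]
This proves (i).

Conversely, suppose $q(\omega)=0$. Then $|p_v(\omega)|=1$ at every internal node. Since $2^{a_j}-1>1$, equation \eqref{equ:correct} shows that a node with correct children has $\omega\notin B_v$, and is therefore correct. By induction the root is correct, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $\vH_i$ act as $\vh$ on the $i$th factor of $(\R^4)^{\otimes k}$ and as the identity on the others. These are commuting symmetric involutions with product $\vH$. Their joint eigenspaces
\[
E_\omega=\{\vx:\vH_i\vx=\omega_i\vx\text{ for all }i\},\qquad\omega\in\{\pm1\}^k,
\]
decompose $\R^n$, and each has dimension $2^k$. With $p,q,R$ from Lemma \ref{lem:poly} and $g=\lfloor48R\rfloor$, set
\[
\vP=2^gp(\vH_1,\dots,\vH_k),\qquad\vQ=2^gq(\vH_1,\dots,\vH_k).
\]
Each row of $\prod_{i\in T}\vH_i$ has $4^{|T|}$ nonzero entries, all equal to $\pm2^{-|T|}$. Only sets with $|T|\leq g$ occur. Hence $\vP$ and $\vQ$ are integer matrices of weight at most $2^{2g}2^{24R}\leq2^{120R}$.

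On $E_\omega$, the matrices $\vP$, $\vQ$ and $\vH$ act as the scalars $2^gp(\omega)$, $2^gq(\omega)$ and $\chi_{[k]}(\omega)$. In particular, $\ker\vQ$ is the sum of the spaces $E_\omega$ with $q(\omega)=0$. Now (i) gives the rank bound, and (ii) gives $\vP=2^g\vH$ on $\ker\vQ$.
\end{proof}

\subsection{Constructing the Matrix}\label{sec:assemble}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat $n=4^k$. For general $n$, use the power of four in $[n,4n)$ and delete the extra columns. This does not increase the weight, and a kernel vector of the smaller matrix extends by zeros to one of the larger. Only the constants change.

Let $s=c_0m/\log(en/m)$, where $c_0\in(0,1/2)$ will be a small absolute constant. We will arrange that
\begin{equation}\label{equ:goal}
\|\vx\|_2\leq\|\vx\|_1/\sqrt s\qquad\text{for all }\vx\in\ker\vA.
\end{equation}
If $s<1$, the zero matrix will do. Assume $s\geq1$, so that $m\geq2$ and $m_0:=\lfloor m/2\rfloor\geq m/3$. The definition of $s$ gives
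\[
s\log(en/s)\leq c_0\big(2+\log(1/c_0)\big)m.
\]

Take $\vD$ and $\vSigma$ from Lemma \ref{lem:dict}, and let $K=\lceil C(n/m)\log^4n\rceil$. For $C$ large, that lemma applies and $m_0K\geq2n\log(en/s)$. Apply Theorem \ref{thm:preserve} with $m_0$ rows, $d=2n$, $\eta=1/2$ and
\[
S=\{\vx:\|\vx\|_2=1,\ \|\vx\|_1\leq\sqrt s\}.
\]
For $c_0$ small enough, the resulting lower bound is positive. Fix a realization $\vPhi$ for which it holds. Then $\vPhi_0=\sqrt{K/d}\,\vPhi$ is an integer matrix of weight at most $K$, and $\ker(\vPhi_0\vD)$ does not meet $S$.

Next apply Theorem \ref{thm:model} with $b=\lceil\log_2(4n/m)\rceil$. Let $\vQ_0$ consist of a maximal linearly independent set of rows of $\vQ$. It has at most $m/4$ rows and the same kernel as $\vQ$. Let $\vA$ be the matrix of the system
\begin{equation}\label{equ:system}
\vQ_0\vx=\vzero,\qquad\vQ_0\vSigma\vx=\vzero,\qquad\vPhi_0\begin{pmatrix}\vP\\\vP\vSigma\end{pmatrix}\vx=\vzero.
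\end{equation}
There are at most $m$ equations, and we add zero rows if necessary.

For $\vx\in\ker\vA$, the first two equations give $\vP\vx=2^g\vH\vx$ and $\vP\vSigma\vx=2^g\vH\vSigma\vx$. The third then says that $\vPhi_0\vD\vx=\vzero$. Thus $\ker\vA$ does not meet $S$, which implies \eqref{equ:goal}.

Finally, $\wt(\vA)\leq K2^{120\sqrt{kb}}$. Each of $\sqrt{kb}$, $\log(n/m)$ and $\log\log n$ is at most a constant multiple of $\sqrt{\log n\,\log(en/m)}$. This gives the weight bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:recovery}]
We use the standard argument of \cite{KT07}. Since $m\geq s$, for $C'$ large the kernel vector $\vv=\widehat\vx-\vx_0$ satisfies $\|\vv\|_2\leq\|\vv\|_1/(4\sqrt s)$. Let $T$ index the $s$ largest entries of $\vx_0$ in absolute value. Then $\|\vv_T\|_1\leq\|\vv\|_1/4$. The inequality $\|\widehat\vx\|_1\leq\|\vx_0\|_1$ implies
\[
\|\vv\|_1\leq2\|\vv_T\|_1+2\sigma_s(\vx_0).
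\]
Hence $\|\vv\|_1\leq4\sigma_s(\vx_0)$, and the claim follows.
\end{proof}

\subsection{The Lower Bound}\label{sec:lower}

As in \cite{GMM22}, we look for a kernel vector that is close to a sparse vector. We obtain it by approximating the projection onto the kernel with a polynomial.

\begin{lemma}\label{lem:local}
Let $\vG\in\R^{n\times n}$ be positive semidefinite, with at most $B$ nonzero entries per column and $\dim\ker\vG\geq\rho n>0$. Let $\beta>0$ satisfy $\|\vG\|_2\leq\beta$, let $r\geq1$ be an integer, and let $\nu n$ be the number of eigenvalues of $\vG$ in $(0,\beta/\sqrt r]$. Then
\[
\frac1{\Delta(\ker\vG)}\leq\sqrt{\frac{(B+1)^r}{n}}+\sqrt{\frac{\nu+e^{-2\sqrt r}}{\rho}}.
\]
\end{lemma}

\begin{proof}
Let $\theta$ denote the last square root. Let $\vPi$ be the orthogonal projection onto $\ker\vG$, and put $\vM=(\vI-\vG/\beta)^r$. Summing over the positive eigenvalues $\lambda$ of $\vG$ gives
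\[
\|\vM-\vPi\|_F^2=\sum_{\lambda>0}(1-\lambda/\beta)^{2r}\leq\big(\nu+e^{-2\sqrt r}\big)n\leq\theta^2\|\vPi\|_F^2.
\]
Hence some nonzero column $\vx=\vPi\ve_j$ satisfies $\|\vx-\vM\ve_j\|_2\leq\theta\|\vx\|_2$. The support $T$ of $\vM\ve_j$ has at most $(B+1)^r$ elements, and $\|\vx_{T^c}\|_2\leq\theta\|\vx\|_2$. Therefore $\|\vx\|_1\leq(\sqrt{|T|}+\theta\sqrt n)\|\vx\|_2$.
\end{proof}

An integer matrix cannot have many small positive eigenvalues, because the product of its positive eigenvalues is an integer when it is positive semidefinite. This is the determinant argument from L\"uck's approximation theorem \cite{L94}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $B=2L^2/\rho$, so that $\log2\leq\log B\leq2\log(2L/\rho)$. Since distortion is at least one, a small choice of $c$ lets us assume that $B\leq\log n$ and that $n$ exceeds any given absolute constant.

After discarding dependent rows, $\vA$ has at most $n$ rows. The set $U$ of columns with $\ell_1$ norm greater than $2L/\rho$ then has $|U|\leq\rho n/2$. Let $\vA_1$ be $\vA$ with these columns replaced by zero, and define
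\[
\vG=\vA_1^\top\vA_1+\sum_{j\in U}\ve_j\ve_j^\top.
\]
Its kernel is $\{\vx\in\ker\vA:\vx_U=\vzero\}$, which has dimension at least $\rho n/2$. The matrix $\vG$ is positive semidefinite, has integer entries, and has weight at most $B$. So it has at most $B$ nonzero entries per column, and $\|\vG\|_2\leq B$.

Take $\beta=B$ and $r=\lceil\sqrt{\log n}\,\rceil$, and define $\nu$ as in Lemma \ref{lem:local}. Up to sign, the product of the positive eigenvalues of $\vG$ is a coefficient of its characteristic polynomial. It is thus at least one, which gives
\[
1\leq B^nr^{-\nu n/2},\qquad\text{that is,}\qquad\nu\leq\frac{2\log B}{\log r}.
\]
For large $n$ we also have $(B+1)^r\leq\sqrt n$ and $e^{-2\sqrt r}\leq\log B/\log r$. Since $\log r\geq\frac12\log\log n$, Lemma \ref{lem:local} with $\rho/2$ in place of $\rho$ yields
\[
\frac1{\Delta(\ker\vA)}\leq\frac1{\Delta(\ker\vG)}\leq n^{-1/4}+\sqrt{\frac{12\log B}{\rho\log\log n}}.
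\]
The second term dominates the first, and the theorem follows.
\end{proof}

\begin{remark}\label{rem:ill}
Lemma \ref{lem:local} allows real entries. Suppose $\vA$ has $n^{o(1)}$ nonzero entries in each row and column, and its kernel has proportional dimension and bounded distortion. Apply the lemma to $\vA^\top\vA$ with $r$ tending slowly to infinity. It shows that $\Omega(n)$ of the positive singular values of $\vA$ are $o(\|\vA\|_2)$. The random matrices of \cite{GMM22} are well conditioned, which is why they cannot give a result like Theorem \ref{thm:main}.
\end{remark}

\section{Estimates for Smaller Weights}\label{sec:small}

Using Theorem \ref{thm:main} as the local constraint in the expander construction of \cite{GLR10,GLW08} improves \eqref{equ:old} for much sparser rows as well.

\begin{theorem}\label{thm:tradeoff}
For each $\rho\in(0,1)$ there are constants $C_\rho$ and $L_\rho$ with the following property. For all $n\geq2$ and $L\geq L_\rho$, there is an integer matrix $\vA$ with $n$ columns, $\wt(\vA)\leq L$, $\dim\ker\vA\geq\rho n$ and
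\[
\Delta(\ker\vA)\leq(\log L)^{C_\rho}\,n^{C_\rho/\log^2L}.
\]
\end{theorem}

For real $t\geq0$, let $\tau_t(\vx)=\min\{\|\vx_{T^c}\|_2:|T|\leq t\}$. A subspace is \emph{$(t,\e)$-spread} if $\tau_t(\vx)\geq\e\|\vx\|_2$ for all its vectors. We quote three facts.

\begin{lemma}[{\cite[Sections 2 and 4]{GLR10}}]\label{lem:GLR}\leavevmode
\begin{enumerate}[(a)]
\item A $(t,\e)$-spread subspace of $\R^n$ has distortion at most $\e^{-2}\sqrt{n/t}$. A subspace of distortion $\Delta$ is $(n/(2\Delta^2),1/(4\Delta))$-spread.
\item For $5\leq d\leq n$, there is a bipartite graph with left vertex set $[n]$, left degrees at most $4$, and all right degrees equal to some $d'=\Theta(d)$, in which every set of at least $t$ left vertices has at least $\Lambda(t):=\min\{t/(2\sqrt d),\sqrt{2nt}/d\}$ neighbors.
\item Let $Y\subset\R^{d'}$ be $(t_*,\e)$-spread. If the restriction of $\vx\in\R^n$ to the neighborhood of each right vertex of this graph lies in $Y$, then $\tau_{t_*\Lambda(t)/4}(\vx)\geq(\e/\sqrt8)\,\tau_t(\vx)$ for $0<t\leq n$.
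\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:tradeoff}]
Constants in this proof may depend on $\rho$. Let $d=\lfloor\exp(c\log^2L)\rfloor$ with $c$ small. By the choice of $L_\rho$, we may assume that $d$ is large. If $n\leq d$, apply Theorem \ref{thm:main} with $m=\lfloor(1-\rho)n\rfloor$, or take the zero matrix if this number is zero.

For $n>d$, take the graph in (b). Theorem \ref{thm:main} gives an integer matrix with $d'$ columns, $\lfloor(1-\rho)d'/4\rfloor$ rows and weight at most $L$, whose kernel $Y$ has bounded distortion. Let $\vA$ impose these equations on the neighborhood of every right vertex. There are at most $4n/d'$ such vertices, so $\dim\ker\vA\geq\rho n$, and $\wt(\vA)\leq L$.

By (a) and (c), there are constants $c_1,c_2\in(0,1)$ such that the sequence
\[
t_0=\tfrac12,\qquad t_{i+1}=c_1\min\big\{\sqrt d\,t_i,\sqrt{nt_i}\big\}
\]
satisfies $\tau_{t_{i+1}}(\vx)\geq c_2\tau_{t_i}(\vx)$ for all $\vx\in\ker\vA$. Note that $\tau_{t_0}(\vx)=\|\vx\|_2$ and $t_i\leq n$.

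Assume $d\geq c_1^{-4}$. While $t_i<n/d$, each step multiplies $t_i$ by at least $d^{1/4}$. Thus $t_i\geq n/d$ after $O(\log n/\log d)$ steps, and this inequality persists. From then on $u_i=c_1^2n/t_i\leq d$ obeys $u_{i+1}=\sqrt{u_i}$. After $O(\log\log d)$ more steps, $t_i\geq c_1^2n/2$. Part (a) now gives
\[
\Delta(\ker\vA)\leq\exp\big(O(\log n/\log d+\log\log d)\big),
\]
which is the claim because $\log d$ is of order $\log^2L$.
\end{proof}

\section{Conclusions and Discussions}\label{sec:concl}

Matrices with $\exp(O(\sqrt{\log n}))$ nonzero entries per row can have almost Euclidean kernels of proportional dimension, while sign matrices with $O(1)$ nonzero entries per row cannot. The construction depends on asking only for a property of the kernel. This permits a one-sided analysis of $\vPhi\vD$, and then the passage to the sparse system \eqref{equ:system}. In line with Remark \ref{rem:ill}, we claim no dimension-free robustness to measurement noise.

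A negative answer to all of (Q1) would prove a superlinear lower bound for linear circuits computing $\vH$, which is a long-standing open problem. Indeed, suppose $\vH$ had a circuit with $O(n)$ gates of fan-in two and arbitrary real coefficients. Take $\vPhi_0$ and $\vD$ from Section \ref{sec:assemble} with $m=n/2$, and add one variable for each gate used to compute $\vD\vx$. Then $\vPhi_0\vD\vx=\vzero$ becomes a system in $O(n)$ variables with $O(\log^4n)$ terms per equation. After the new variables are scaled to have total Euclidean norm at most $\|\vx\|_2$, its solution space has proportional dimension and bounded distortion.

We do not know whether the bound $\exp(O(\sqrt{\log n}))$ is optimal. It would also be interesting to remove the two random choices in the construction, namely $\vSigma$ and $\vPhi$.

\end{document}
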